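# Counterexamples to the quasi-equivalence conjecture and to Pełczyński's basis problem for nuclear Fréchet spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nuclear Fréchet space that has continuum many pairwise non-quasi-equivalent bases, and a complemented subspace without a basis. This disproves Mityagin's quasi-equivalence conjecture (1961) and Bessaga's conjecture (1968), and answers Pełczyński's problem (1970) in the negative. The space can be chosen as a closed subspace of $s$, or as a quotient of $s$.

## 1. Introduction

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$, "basis" means Schauder basis, and $s$ is the space of rapidly decreasing sequences.

Let $(f_i)$ and $(e_j)$ be bases of Fréchet spaces $G$ and $E$. We say that $(f_i)$ is *quasi-equivalent to a subsequence* of $(e_j)$ if there is an isomorphic embedding $R:G\to E$ with $Rf_i=\gamma_i e_{\sigma(i)}$, where $\gamma_i\ne0$ and $\sigma$ is injective. If $\sigma$ is bijective, the bases are *quasi-equivalent*.

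We consider three classical questions about a nuclear Fréchet space $E$ with a basis.

1. **The quasi-equivalence conjecture** (Mityagin [16, §8.3]). Are any two bases of $E$ quasi-equivalent?
2. **Bessaga's conjecture** [1]. Is every basis of a complemented subspace of $E$ quasi-equivalent to a subsequence of the given basis?
3. **Pełczyński's problem** [19]. Does every complemented subspace of $E$ have a basis?

### Previous results

Quasi-equivalence was proved by Dragilev [7] for the holomorphic functions on the disc, and by Mityagin [16] for nuclear power series spaces. Crone and Robinson [6] and Kondakov [13] proved it for all nuclear Fréchet spaces with a regular basis, a notion due to Dragilev [8]. For work on non-regular spaces see [4, 24] and their references. Ciaś [5] records the conjecture as open even for closed subspaces of $s$.

Bessaga's conjecture is known in special classes, for example for unstable Köthe spaces [18].

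Pełczyński's problem has a positive answer for nuclear power series spaces of finite type [17]. Dronov and Kaplitskii [9] gave a positive answer for nuclear Köthe spaces with a regular basis of type $(d_1)$, and in particular for $s$; see also [23]. Taskinen [21] found a counterexample among non-nuclear Fréchet–Schwartz spaces.

### New results

All three questions have negative answers.

**Theorem.** *There is a nuclear Fréchet space $E$ with the following properties.*

**(A)** *$E$ has continuum many bases, none of which is quasi-equivalent to a subsequence of another.*

**(B)** *$E$ has a complemented subspace without a basis.*

*One such space is isomorphic to a closed subspace of $s$, and another to a quotient of $s$.*

The last two requirements cannot be combined. A space that is both a subspace and a quotient of $s$ is isomorphic to a complemented subspace of $s$ [15, §31], and then (B) is excluded by [9].

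**Corollary.** *The Schwartz algebra $(\mathcal S(\mathbb R^2),\times)$ with the Moyal product has continuum many closed commutative $*$-subalgebras that are mutually isomorphic as Fréchet spaces but pairwise non-isomorphic as Fréchet algebras.*

### Method

Our setting resembles the filtration of Várilly and Gracia-Bondía [22, §§4–5]. They expand operators in matrix units and describe $\mathcal L(s)$ as an intersection of unions, $\bigcap_k\bigcup_l\mathcal G_{k,-l}$, of weighted matrix spaces. Replacing one matrix norm by another costs only a shift of the indices, and trace questions become estimates of double series.

We use the classical analogue for Köthe spaces. We first build finite matrices, controlling only the index shift required by their supports. We then choose weights so that this shift absorbs all matrix norms and dimensions.

The main new ingredient is Proposition 4. It factors an identity matrix, with index shift one, through a set in which very few elements resemble the original ones. Part (A) then follows by counting, and part (B) from a negative partial trace.

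Several other ideas have earlier sources. Our finite problem is related to the constrained invertibility problems of Bjerkevik and Botnan [2, 3]. The use of Ramsey's theorem on interlacing tuples was suggested by Kalton's work [12]. Section 4 uses a finite form of the Eilenberg–Pełczyński swindle.

Apart from Ramsey's theorem [11], the proof of the Theorem uses only textbook functional analysis [14, 15].

## 2. A Ramsey lemma

Write $[n]=\{1,\dots,n\}$. All intervals are intervals of integers. For sets of integers, $I<I'$ means $\max I<\min I'$. Let $\mathrm{Inc}(n)$ be the set of strictly increasing maps $[n]\to\mathbb N$, and let $\mathrm{Inc}(n,m)$ consist of those with values in $[m]$. Let $\iota_0:[n]\to[m]$ be the inclusion.

The first lemma is a form of the known link between Ramsey's theorem and amenability (compare [20]). We include the proof.

**Lemma 1.** *Let $n\le m$ and $\delta>0$. There is a finite nonempty family $(g_t)_{t\in S}$ in $\mathrm{Inc}(m)$, with repetitions allowed, with the following property. For each $\iota\in\mathrm{Inc}(n,m)$ there is a permutation $\sigma$ of $S$ such that*
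$$g_{\sigma(t)}\circ\iota_0=g_t\circ\iota$$
*for all but at most $\delta|S|$ values of $t$.*

*Proof.* Take the $\ell^1$-sum of copies of the real space $\ell^1(\mathrm{Inc}(n))$, indexed by $\iota\in \mathrm{Inc}(n,m)$. In it consider the vectors
$$D(g)=\big(\mathbf 1_{\{g\circ\iota\}}-\mathbf 1_{\{g\circ\iota_0\}}\big)_\iota,\qquad g\in\mathrm{Inc}(m).$$
We claim that $0$ lies in their closed convex hull. Otherwise the Hahn–Banach theorem gives bounded real functions $h_\iota$ on $\mathrm{Inc}(n)$ with
$$\sum_\iota\big(h_\iota(g\circ\iota)-h_\iota(g\circ\iota_0)\big)\ge1\quad\text{for all }g\in\mathrm{Inc}(m).$$
Identify $\mathrm{Inc}(n)$ with the $n$-element subsets of $\mathbb N$. By Ramsey's theorem there is an infinite set on whose $n$-element subsets each $h_\iota$ oscillates by less than $1/|\mathrm{Inc}(n,m)|$. Any $g$ with values in this set gives a contradiction.

Hence some rational convex combination of the $D(g)$ has norm at most $\delta$. Write it as $|S|^{-1}\sum_{t\in S}D(g_t)$. For each $\iota$, the counting measures of the families $(g_t\circ\iota)_t$ and $(g_t\circ\iota_0)_t$ differ by at most $\delta|S|$ in $\ell^1$. Match equal members as far as possible, and extend this matching to a permutation. ∎

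Let $I_1<I_2$ be nonempty intervals in $[n]$. A sequence $f_1,\dots,f_q$ in $\mathrm{Inc}(n)$ is an **$(I_1,I_2)$-fan** if its members agree outside $I_1\cup I_2$ and
$$f_1(I_1)<\dots<f_q(I_1),\qquad f_1(I_2)>\dots>f_q(I_2).$$
A single map counts as a fan.

**Lemma 2.** *For $n\in\mathbb N$ and $\eta>0$ there is a finite nonempty family $(f_\omega)_{\omega\in\Omega}$ in $\mathrm{Inc}(n)$ with the following property. For every pair of nonempty intervals $I_1<I_2$ in $[n]$, the set $\Omega$ has a partition into at most $\eta|\Omega|$ classes, each of which, suitably ordered, indexes an $(I_1,I_2)$-fan.*

*Proof.* Choose an integer $q\ge2/\eta$. Apply Lemma 1 with $m=qn$ and $\delta=q^{-2}$. Put $\Omega=S\times[q]$ and $f_{(t,\alpha)}=g_t\circ\iota_0$.

Given $I_1<I_2$, replace each of these two intervals in the ordered set $[n]$ by $q$ consecutive copies of itself. The resulting ordered set embeds in $[m]$. Let $\iota_\alpha\in\mathrm{Inc}(n,m)$ use the $\alpha$-th copy of $I_1$ and the $(q+1-\alpha)$-th copy of $I_2$. Then $(g_t\circ\iota_\alpha)_{\alpha\le q}$ is a fan for every $t$.

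Let $\sigma_\alpha$ be the permutation that Lemma 1 gives for $\iota_\alpha$. For all but at most $q\delta|S|$ values of $t$, we have $g_{\sigma_\alpha(t)}\circ\iota_0=g_t\circ\iota_\alpha$ for every $\alpha$. Each such $t$ gives a class $\{(\sigma_\alpha(t),\alpha):\alpha\le q\}$ that indexes a fan. These classes are disjoint.

At most $q^2\delta|S|=|S|$ elements of $\Omega$ remain, and we make them singleton classes. The total number of classes is at most $2|S|\le\eta|\Omega|$. ∎

## 3. Factoring the identity

A **profile** is a bounded nondecreasing sequence $x=(x_r)_{r\ge1}$ of nonnegative integers. It is **$d$-strict** if $x_1<\dots<x_d$. A **labelled set** is a finite set in which each element $i$ carries a profile $x(i)$. Different elements may carry the same profile.

For labelled sets $X,Y$, a linear map $T:\mathbb K^X\to\mathbb K^Y$ has **loss at most $c$** if
$$T_{ji}\ne0\quad\Longrightarrow\quad x_r(j)\le x_{r+c}(i)\ \text{ for all }r.$$
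Such maps form a linear space, and the bounds on losses add under composition.

Throughout this section, fix integers with
$$1\le k_1<l_1,\qquad l_1+1<k_2<l_2<d.$$

Let $x,y$ be strictly increasing $d$-tuples of positive integers, and let $k_\nu\le p_\nu\le l_\nu$ for $\nu=1,2$. The pair $(x,y)$ has **type $(p_1,p_2)$** if:

- **(T1)** $y_r=x_r$ for $r\notin[k_1,p_1]\cup[k_2,p_2]$;
- **(T2)** $y_r<x_{k_\nu}$ for $k_\nu\le r<p_\nu$ and $\nu=1,2$;
- **(T3)** $x_{p_\nu}\le y_{p_\nu}$ for $\nu=1,2$.

The type is **terminal** if $p_1=l_1$ or $p_2=l_2$. The pair $(x,x)$ has type $(k_1,k_2)$.

Condition (T1) applies to $r=p_\nu+1$, and to $r=k_\nu-1$ when this is positive. In particular $y_{p_\nu}<y_{p_\nu+1}=x_{p_\nu+1}$. For $r\ne p_1,p_2$ we have $y_r\le x_r$. So every pair that has a type satisfies
$$y_r\le x_{r+1}\qquad(1\le r<d).\tag{1}$$

**Lemma 3.** *Let $(x,y)$ have nonterminal type $(p_1,p_2)$, with all entries in $[n]$. Put $I_\nu=[x_{k_\nu},y_{p_\nu}]$. Then $I_1<I_2$. If $f_1,\dots,f_q$ is an $(I_1,I_2)$-fan, acting entrywise on tuples, then $(f_\alpha x,f_\beta y)$ has type*
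$$(p_1+1,p_2)\ \text{ if }\alpha>\beta,\qquad (p_1,p_2)\ \text{ if }\alpha=\beta,\qquad (p_1,p_2+1)\ \text{ if }\alpha<\beta.$$

*Proof.* We have $y_{p_1}<x_{p_1+1}\le x_{k_2}$, so $I_1<I_2$. By (T1)–(T3), the entries of $x$ in $I_\nu$ are exactly $x_{k_\nu},\dots,x_{p_\nu}$, and the only entry of $y$ in $I_\nu$ is $y_{p_\nu}$.

Put $x'=f_\alpha x$ and $y'=f_\beta y$. For $r\ne p_1,p_2$ we have $y_r\notin I_1\cup I_2$, so $y'_r=f_\alpha(y_r)$. Thus $(x',y')$ satisfies (T1) and (T2) for $(p_1,p_2)$. The case $\alpha=\beta$ is clear.

If $\alpha>\beta$, then $f_\beta(I_1)<f_\alpha(I_1)$ and $f_\alpha(I_2)<f_\beta(I_2)$. Hence
$$y'_{p_1}<x'_{k_1},\qquad x'_{p_2}<y'_{p_2}.$$
Also $x'_{p_1+1}=y'_{p_1+1}$ by (T1). These are the remaining conditions for type $(p_1+1,p_2)$. The case $\alpha<\beta$ is the same with the two intervals interchanged. ∎

Thus every off-diagonal pair advances one of the two indices. This is why a fan moves its two intervals in opposite directions.

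**Proposition 4.** *For every $\varepsilon>0$ there are labelled sets $J\ne\emptyset$ and $F=W\sqcup K$, and linear maps $A:\mathbb K^J\to\mathbb K^F$ and $B:\mathbb K^F\to\mathbb K^J$, such that:*

1. *$BA=\mathrm{Id}$, the map $A$ has loss $0$, and $B$ has loss at most $1$;*
2. *$|W|\le\varepsilon|J|$;*
3. *all profiles in $J$ and $W$ are $d$-strict, and each profile in $K$ is constant on $[k_1,l_1]$ or on $[k_2,l_2]$;*
4. *$(AB)_{zz}=0$ for all $z\in K$.*

*Proof.* Until the last paragraph, labels are $d$-tuples. Put $h=(l_1-k_1)+(l_2-k_2)$.

For $t=0,\dots,h$ we construct finite sets $J\ne\emptyset$ and $W$, labelled by strictly increasing tuples of positive integers, together with an identity
$$\mathrm{Id}_{\mathbb K^J}=\sum_{w\in W}v_wu_w^{\mathsf T}+\sum_{(i,j,\gamma)\in\mathcal E}\gamma\,e_je_i^{\mathsf T}.\tag{2}$$
Here $u_w,v_w\in\mathbb K^J$, and $\mathcal E$ is a finite list of *errors* $(i,j,\gamma)$ with $i,j\in J$ and $\gamma=\pm1$. At stage $t$ we require:

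- **(S1)** If $u_w(i)\ne0$, then $x_r(w)\le x_r(i)$ for $r\le d$. If $v_w(j)\ne0$, then $x_r(j)\le x_{r+1}(w)$ for $r<d$.
- **(S2)** For each error, $(x(i),x(j))$ has a type that is terminal or satisfies $p_1+p_2=k_1+k_2+t$.
- **(S3)** $|W|\le (t\varepsilon/h)|J|$.

*Stage $0$.* Take $J=\{i\}$ with $x(i)=(1,\dots,d)$, take $W=\emptyset$, and use the single error $(i,i,1)$.

*From stage $t$ to stage $t+1$.* Choose $n$ so that all labels have entries in $[n]$. Choose $\eta>0$ with $\eta|\mathcal E|\le\varepsilon|J|/h$, and take $(f_\omega)_{\omega\in\Omega}$ from Lemma 2.

Form the direct sum of $|\Omega|$ copies of (2), and apply $f_\omega$ to all labels in copy $\omega$. This preserves (S1) and all types. The new set $J$ is $J\times\Omega$. Keep all copies of the elements of $W$ and of the terminal errors.

Now treat each nonterminal error $(i,j,\gamma)$ of stage $t$ separately. Let $I_1,I_2$ be the intervals that Lemma 3 associates with $(x(i),x(j))$. Partition $\Omega$ into at most $\eta|\Omega|$ classes indexing $(I_1,I_2)$-fans. For a class $\omega_1,\dots,\omega_q$, put $i_\alpha=(i,\omega_\alpha)$ and $j_\alpha=(j,\omega_\alpha)$. Rewrite the corresponding $q$ copies of the error as
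$$\gamma\sum_\alpha e_{j_\alpha}e_{i_\alpha}^{\mathsf T}
=\Big(\gamma\sum_\beta e_{j_\beta}\Big)\Big(\sum_\alpha e_{i_\alpha}\Big)^{\mathsf T}
-\gamma\sum_{\alpha\ne\beta}e_{j_\beta}e_{i_\alpha}^{\mathsf T}.\tag{3}$$

The terms with $\alpha\ne\beta$ become new errors. By Lemma 3 they satisfy (S2) at stage $t+1$.

The rank-one term becomes $v_wu_w^{\mathsf T}$ for one new element $w$, with label
$$x_r(w)=\min_\alpha x_r(i_\alpha).$$
This tuple is strictly increasing. By Lemma 3 and (1), $x_r(j_\beta)\le x_{r+1}(i_\alpha)$ for all $\alpha,\beta$ and $r<d$. Hence $w$ satisfies (S1).

The new set $W$ has at most $|\Omega|\,|W|+\eta|\Omega|\,|\mathcal E|$ elements. This gives (S3) and completes the induction.

*The terminal errors.* At stage $h$ every error is terminal. For each error $(i,j,\gamma)$, choose $\nu$ with $p_\nu=l_\nu$. Introduce an element $z$ with $u_z=e_i$, $v_z=\gamma e_j$, and the nondecreasing label
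$$x_r(z)=\begin{cases}x_{k_\nu}(i),&k_\nu\le r\le l_\nu,\\ x_r(i),&\text{otherwise.}\end{cases}$$
Let $K$ be the set of these elements.

Clearly $x_r(z)\le x_r(i)$. If $r+1\notin[k_\nu,l_\nu]$, then $x_r(j)\le x_{r+1}(z)$ by (1). If $r+1\in[k_\nu,l_\nu]$, then (T2) gives
$$x_r(j)\le x_{l_\nu-1}(j)<x_{k_\nu}(i)=x_{r+1}(z).$$
So (S1) also holds for $z$. Moreover $x_{k_\nu}(j)<x_{k_\nu}(i)$, so $i\ne j$ and $u_z^{\mathsf T}v_z=0$.

Let $A$ have rows $u_f^{\mathsf T}$ and let $B$ have columns $v_f$, for $f\in F=W\sqcup K$. Then (2) says that $BA=\mathrm{Id}$, and $(AB)_{zz}=u_z^{\mathsf T}v_z=0$ for $z\in K$. Finally, extend every label to a profile by setting $x_r=N$ for $r>d$, where $N$ is the largest entry of any label. The bounds on the losses follow from (S1). ∎

## 4. The finite blocks

Call a triple of integers $\pi=(L,l_1,l_2)$ **admissible** if $L>1$, $l_1>L+1$ and $l_2>l_1+L+2$. For such a triple, apply Proposition 4 with
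$$k_1=1,\qquad k_2=l_1+2,\qquad d=l_2+1,\qquad \varepsilon=1/(2L).$$
Call a profile, or an element carrying it, **$\pi$-flat** if it is constant on at least one of the three intervals
$$[1,L],\qquad[L+1,l_1],\qquad[l_1+L+2,l_2].\tag{4}$$

The maps $P=AB$ and $Q=\mathrm{Id}-P$ are projections on $\mathbb K^F$ with loss at most $1$. We have $\operatorname{tr}P=|J|$, and the diagonal of $P$ vanishes on $K$. Therefore
$$\sum_{w\in W}Q_{ww}=|W|-|J|\le-1.\tag{5}$$

For a labelled set $Y$ and $t\ge0$, let $Y[t]$ be a copy of $Y$ with the shifted profiles $r\mapsto x_{r-t}(i)$, where $x_r(i)=0$ for $r\le0$. Put
$$U=J[0]\sqcup F[1]\sqcup\dots\sqcup F[L],\qquad V=F[0]\sqcup\dots\sqcup F[L-1]\sqcup J[L].$$

**Lemma 5.** *There is an isomorphism $T:\mathbb K^U\to\mathbb K^V$ such that $T$ and $T^{-1}$ have loss at most $2$. All elements of $K[0]$ are $\pi$-flat, and fewer than $|J|$ elements of $V$ are not $\pi$-flat.*

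*Proof.* Define
$$T(\xi,\eta_1,\dots,\eta_L)=(A\xi+Q\eta_1,\ P\eta_1+Q\eta_2,\ \dots,\ P\eta_{L-1}+Q\eta_L,\ B\eta_L).$$
Since $BA=\mathrm{Id}$, $QA=0$ and $BQ=0$, its inverse is
$$(\zeta_0,\dots,\zeta_{L-1},\xi')\mapsto(B\zeta_0,\ Q\zeta_0+P\zeta_1,\ \dots,\ Q\zeta_{L-2}+P\zeta_{L-1},\ Q\zeta_{L-1}+A\xi').$$
Each nonzero block of these two maps is one of $A,B,P,Q$, acting between sets whose shifts differ by at most $1$. So both maps have loss at most $2$.

The profiles in $J[L]$ vanish on $[1,L]$. For $0\le t\le L$, each profile in $K[t]$ is constant on some $[k_\nu+t,l_\nu+t]$. This contains $[k_\nu+L,l_\nu]$, which is one of the intervals (4). The remaining elements of $V$ number $L|W|<|J|$. ∎

Let $\psi:\mathbb N\to\mathbb N$ satisfy $\psi(k)>k$ for all $k$. Profiles $x,y$ are **$(\psi,d)$-close** if
$$x_k\le y_{\psi(k)}\quad\text{and}\quad y_k\le x_{\psi(k)}\qquad(1\le k\le d).$$

**Lemma 6.** *For each such $\psi$ there is an admissible $\pi$ such that, with $d=l_2+1$, no $d$-strict profile is $(\psi,d)$-close to a $\pi$-flat profile.*

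*Proof.* Put $\chi(k)=\psi(\psi(k)+1)$, and set
$$L=\chi(1),\qquad l_1=\chi(L+1),\qquad l_2=\chi(l_1+L+2).$$
Each interval in (4) has the form $[k,\chi(k)]$, with $k<\psi(k)+1<\chi(k)<d$. If $x$ is $d$-strict and $y$ is $(\psi,d)$-close to $x$, then
$$y_k\le x_{\psi(k)}<x_{\psi(k)+1}\le y_{\chi(k)}.$$
So $y$ is not constant on that interval. ∎

## 5. The spaces

Choose a sequence $(\pi_n,c_n)_{n\ge1}$ in which every pair consisting of an admissible triple and a positive integer occurs infinitely often. A subscript $n$ marks the objects built in Section 4 from $\pi_n$. Put
$$X_n=U_n\sqcup V_n,\qquad X=\bigsqcup_nX_n,\qquad M_n=|X_1|+\dots+|X_n|.$$

Let $N_n$ be the largest value of a profile in $X_n$. Let $\Gamma_n\ge1$ bound the unweighted $\ell^1$ operator norms of $T_n$, $T_n^{-1}$ and $Q_n$. Put
$$\varepsilon_n=2^{-n}M_n^{-2}\Gamma_n^{-1}.$$
Choose numbers $\rho_n\ge n$ recursively so that
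$$e^{-\rho_n/n}\le\varepsilon_n,\qquad \rho_n\ge n\,\rho_{n'}^{\,1+N_{n'}}\ \text{ for all }n'<n.$$

We treat two systems of weights at once. For $i\in X_n$ and $k\ge1$, define
$$\begin{aligned}
\text{Case I:}\quad&b_k(i)=\rho_n^{\,1+x_k(i)},& a_k(i)&=\exp\big(2^kb_k(i)\big);\\
\text{Case II:}\quad&b_k(i)=\rho_n^{\,1+N_n-x_k(i)},& a_k(i)&=\exp\big(-2^{-k}b_k(i)\big).
\end{aligned}$$
In both cases $a_k\le a_{k+1}$. More precisely,
$$\text{I:}\quad 1\le a_k,\ \ a_k^2\le a_{k+1};\qquad\qquad\text{II:}\quad a_k\le1,\ \ a_k\le a_{k+1}^2.\tag{6}$$

For $Y\subset X$, let
$$\lambda(Y)=\Big\{\xi\in\mathbb K^Y:\ \|\xi\|_k=\sum_{i\in Y}|\xi(i)|\,a_k(i)<\infty\ \text{ for all }k\Big\}.$$
This is a Fréchet space, and the unit vectors $e_i$ form a basis in any enumeration.

**Lemma 7.** *Let $i\in X_n$, $j\in X_{n'}$ and $k,l\ge1$. Suppose that $m=\max(n,n')\ge2^{1+\max(k,l)}$.*

*(a) Let $n=n'$. If $x_k(i)<x_l(j)$, or if $x_k(i)=x_l(j)$ and $k<l$, then $a_k(i)\le\varepsilon_m a_l(j)$.*

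*(b) If $n\ne n'$, then $\min\{a_l(i)/a_k(j),\ a_l(j)/a_k(i)\}\le\varepsilon_m$.*

*Proof.* Let $\kappa,\kappa'$ belong to $\{2^k,2^l\}$ in Case I, and to $\{2^{-k},2^{-l}\}$ in Case II. Then $\kappa\ge2/m$ and $\kappa'\le m\kappa/2$. Hence
$$b\ge\rho_m,\quad b\ge mb'>0\quad\Longrightarrow\quad \kappa b-\kappa'b'\ge\kappa b/2\ge\rho_m/m.\tag{7}$$

(a) If $x_k(i)<x_l(j)$, then $b_l(j)\ge m\,b_k(i)$ in Case I, and $b_k(i)\ge m\,b_l(j)$ in Case II. In both cases (7) gives
$$\log a_l(j)-\log a_k(i)\ge\rho_m/m.$$
If $x_k(i)=x_l(j)$ and $k<l$, then $b_k(i)=b_l(j)\ge\rho_m$. The same inequality follows, because $2^l-2^k$ and $2^{-k}-2^{-l}$ are both at least $1/m$. Now use $e^{-\rho_m/m}\le\varepsilon_m$.

(b) By symmetry, assume $n=m>n'$. Then $b_p(i)\ge\rho_m\ge m\,b_q(j)$ for all $p,q$. By (7), $a_l(j)/a_k(i)\le\varepsilon_m$ in Case I, and $a_l(i)/a_k(j)\le\varepsilon_m$ in Case II. ∎

### Nuclearity and relation to $s$

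By Lemma 7(a), $a_k\le\varepsilon_na_{k+1}$ on $X_n$ for all large $n$. So $\sum_{i\in X}a_k(i)/a_{k+1}(i)<\infty$. By the Grothendieck–Pietsch criterion [15, 28.16], every $\lambda(Y)$ is nuclear.

In Case I, (6) and the Cauchy–Schwarz inequality give $\|\xi\|_k^2\le\|\xi\|_1\|\xi\|_{k+1}$. This is property (DN), so $\lambda(Y)$ is isomorphic to a closed subspace of $s$ by Vogt's theorem [15, 31.5].

In Case II we have $a_ka_l\le a_{k+1}^2$ for all $k,l$. Thus the dual norms satisfy $(\|y\|^*_{k+1})^2\le\|y\|_k^*\|y\|_l^*$. This implies property $(\Omega)$, so $\lambda(Y)$ is isomorphic to a quotient of $s$ by the Vogt–Wagner theorem [15, 31.6].

### Block operators

Let $Z_n$ be any of $T_n$, $T_n^{-1}$, $Q_n$. If $(Z_n)_{ji}\ne0$, then $x_k(j)\le x_{k+2}(i)$. For fixed $k$ and all large $n$, Lemma 7(a) therefore gives
$$\|Z_ne_i\|_k\le\Gamma_n\varepsilon_n\,a_{k+2}(i)\le\|e_i\|_{k+2}.$$
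Only finitely many $i$ lie in the remaining blocks. Hence direct sums of these maps are continuous.

For $\Sigma\subset\mathbb N$, put
$$Y_\Sigma=\bigsqcup_{n:\,c_n\in\Sigma}U_n\ \sqcup\bigsqcup_{n:\,c_n\notin\Sigma}V_n,\qquad E=\lambda(Y_\emptyset).$$
Using $T_n$ when $c_n\in\Sigma$, and the identity otherwise, we obtain
$$\lambda(Y_\Sigma)\cong E\qquad\text{for every }\Sigma\subset\mathbb N.\tag{8}$$

### Controlled matrices

Call a nonnegative matrix $H=(H_{ji})_{i,j\in X}$ **controlled** if for every $k$ there are $\phi(k)$ and $C_k$ with
$$H_{ji}\,a_k(j)\le C_k\,a_{\phi(k)}(i)\qquad(i,j\in X).$$
This is the usual continuity condition for our weights, analogous to the "intersection of unions" condition of [22]. A sum of two controlled matrices is controlled.

**Lemma 8.** *Let $H$ be controlled. There is $\psi:\mathbb N\to\mathbb N$ with $\psi(k)>k$ such that, for each $d$, there are $C$ and $m_0$ with the following property. If $i\in X_n$, $j\in X_{n'}$ and $m=\max(n,n')\ge m_0$, then*
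$$H_{ji}H_{ij}\le C\varepsilon_m,$$
*unless $n=n'$ and the profiles of $i$ and $j$ are $(\psi,d)$-close.*

*Proof.* We may assume $\phi(k)>k$. We first find $\psi$ and constants $C'_k$ such that
$$H_{ji}H_{ij}\le C'_k\,\frac{a_{\psi(k)}(i)}{a_k(j)}\qquad\text{for all }i,j,k.\tag{9}$$

In Case I, put $k'=1+\max(k,\phi(1))$ and $\psi(k)=\phi(k')$. By (6),
$$H_{ji}\le C_{k'}\frac{a_{\psi(k)}(i)}{a_{k'}(j)}\le C_{k'}\frac{a_{\psi(k)}(i)}{a_k(j)\,a_{\phi(1)}(j)},\qquad H_{ij}\le C_1a_{\phi(1)}(j).$$
In Case II, put $\psi(k)=\phi(k)+1$. By (6),
$$H_{ji}\le C_k\frac{a_{\psi(k)}(i)^2}{a_k(j)},\qquad H_{ij}\le\frac{C_{\psi(k)}}{a_{\psi(k)}(i)}.$$
Multiplying the two bounds gives (9) in each case. The left side of (9) is symmetric in $i$ and $j$.

Given $d$, put $C=\max_{k\le d}C'_k$ and $m_0=\max_{k\le d}2^{1+\psi(k)}$. If $n\ne n'$, use (9) with $k=1$ and Lemma 7(b). If $n=n'$ and the profiles are not close, then, after possibly interchanging $i$ and $j$, we have $x_{\psi(k)}(i)<x_k(j)$ for some $k\le d$. Use (9) and Lemma 7(a). ∎

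## 6. Proof of the Theorem

The following arguments apply in both Case I and Case II.

### Part (A)

**Claim.** *If $\Sigma\not\subset\Sigma'$, there is no isomorphic embedding $R:\lambda(Y_\Sigma)\to\lambda(Y_{\Sigma'})$ of the form $Re_i=\gamma_ie_{\sigma(i)}$.*

Suppose that $R$ exists. Then $\sigma$ is injective and each $\gamma_i\ne0$. Since $R$ is continuous, the matrix with entries $|\gamma_i|$ at $(\sigma(i),i)$, and zeros elsewhere, is controlled. Since $R^{-1}$ is continuous on the range of $R$, the matrix with entries $|\gamma_i|^{-1}$ at $(i,\sigma(i))$ is controlled too. Their sum $H$ satisfies
$$H_{\sigma(i),i}\,H_{i,\sigma(i)}\ge1\qquad(i\in Y_\Sigma).$$

Take $\psi$ from Lemma 8, then $\pi$ and $d$ from Lemma 6, and then $C$ and $m_0$ from Lemma 8. Fix $c\in\Sigma\setminus\Sigma'$. Choose $n\ge m_0$ with $(\pi_n,c_n)=(\pi,c)$ and $C\varepsilon_n<1$.

Let $i\in J_n[0]\subset U_n\subset Y_\Sigma$. By Lemma 8, $\sigma(i)$ lies in $X_n\cap Y_{\Sigma'}=V_n$, and its profile is $(\psi,d)$-close to the $d$-strict profile of $i$. By Lemma 6, $\sigma(i)$ is not $\pi$-flat. So $V_n$ has at least $|J_n|$ elements that are not $\pi$-flat. This contradicts Lemma 5 and proves the Claim.

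The sets
$$\Sigma_D=\{2r:r\in D\}\cup\{2r-1:r\in\mathbb N\setminus D\},\qquad D\subset\mathbb N,$$
are pairwise incomparable under inclusion. Transport the unit vector bases of the spaces $\lambda(Y_{\Sigma_D})$ to $E$ by (8). By the Claim, these bases have property (A).

### Part (B)

Identify $F_n=W_n\sqcup K_n$ with $F_n[0]\subset V_n$, and put $F_*=\bigsqcup_nF_n$. Let $\Pi$ act as $Q_n$ on each $\mathbb K^{F_n}$, and as zero on the other coordinates of $E$. By Section 5, $\Pi$ is a continuous projection. We show that $G=\Pi E$ has no basis.

Suppose that $(g_t)$ is a basis of $G$. Let $g_t^*\in E'$ be its coefficient functionals composed with $\Pi$. The Dynin–Mityagin theorem [15, 28.12] says that every basis of a nuclear Fréchet space is absolute. Thus for each $k$ there are $\phi(k)$ and $C_k$ with
$$\sum_t|g_t^*(\xi)|\,\|g_t\|_k\le C_k\|\xi\|_{\phi(k)}\qquad(\xi\in E).$$
Taking $\xi=e_i$, we see that the matrix
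$$H_{ji}=\sum_t|g_t^*(e_i)|\,|g_t(j)|\qquad(i,j\in F_*),$$
extended by zero, is controlled. Choose $\psi,\pi,d,C,m_0$ for this matrix as in part (A). Let $n\ge m_0$ satisfy $\pi_n=\pi$.

Put $\tau_t(i)=g_t^*(e_i)\,g_t(i)$. Each $g_t$ is supported in $F_*$, so
$$\sum_{i\in F_*}\tau_t(i)=g_t^*(g_t)=1,\qquad \sum_t\tau_t(i)=\Pi_{ii}.$$
Both series converge absolutely. Moreover,
$$\sum_t|\tau_t(i)\tau_t(j)|=\sum_t|g_t^*(e_i)g_t(j)|\,|g_t^*(e_j)g_t(i)|\le H_{ji}H_{ij}.$$

Let $\theta_t=\sum_{i\in W_n}\tau_t(i)$. By (5),
$$\sum_t\theta_t=|W_n|-|J_n|\le-1.\tag{10}$$

Consider $i\in W_n$ and $j\in F_*\setminus W_n$. Either $j$ lies in another block, or $j\in K_n$. In the second case the profile of $i$ is $d$-strict and that of $j$ is $\pi$-flat, so they are not $(\psi,d)$-close. Hence the bound of Lemma 8 applies to all these pairs. At most $M_m^2$ of the pairs have larger block index equal to $m$. Therefore
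$$\sum_t|\theta_t(1-\theta_t)|\le\sum_{i\in W_n}\ \sum_{j\in F_*\setminus W_n}H_{ji}H_{ij}\le C\sum_{m\ge n}M_m^2\varepsilon_m\le C\,2^{1-n}.$$

Every scalar $\theta$ satisfies $\operatorname{Re}\theta\ge-|\theta(1-\theta)|$, because $|1-\theta|\ge1$ when $\operatorname{Re}\theta<0$. So
$$\sum_t\operatorname{Re}\theta_t\ge-C\,2^{1-n}.$$
There are arbitrarily large $n$ with $\pi_n=\pi$, and for large $n$ this contradicts (10). Hence $G$ has no basis. ∎

## 7. Proof of the Corollary

Take $\mathbb K=\mathbb C$ and the weights of Case I.

Ciaś [5, Theorem 1, (4)⇒(1)] proved the following. Suppose that a nuclear Köthe space has one weight bounded below by a positive constant, and that the square of each weight is dominated by a multiple of another weight. Then, with pointwise operations, it is isomorphic as a Fréchet $*$-algebra to a closed commutative $*$-subalgebra of the algebra $\mathcal L(s',s)$ of rapidly decreasing matrices.

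By (6), this applies to every $\lambda(Y_{\Sigma_D})$. Expansion in the twisted Hermite basis $f_{mn}$ identifies the $*$-algebra of rapidly decreasing matrices with $(\mathcal S(\mathbb R^2),\times)$ [10, 22].

By (8), the resulting subalgebras are all isomorphic as Fréchet spaces. The minimal nonzero idempotents of $\lambda(Y_{\Sigma_D})$ are exactly its unit vectors. An isomorphism of Fréchet algebras between two of these algebras would therefore have the form $e_i\mapsto e_{\sigma(i)}$. The Claim in Section 6 excludes this for distinct sets $D$. ∎
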